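\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RRR}{\mathbb{R}}
\newcommand{\ZZZ}{\mathbb{Z}}
\newcommand{\CCC}{\mathbb{C}}
\newcommand{\TTT}{\mathbb{T}}
\newcommand{\HHH}{\mathbb{H}}
\newcommand{\UUU}{\mathbb{U}}
\newcommand{\EEE}{\mathbb{E}}
\newcommand{\PPP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
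\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\eps}{\epsilon}
\newcommand{\kF}{k_{\mathrm F}}
\newcommand{\GS}{\mathrm{GS}}
\newcommand{\FB}{\mathrm{FB}}
\newcommand{\RPA}{\mathrm{RPA}}
\newcommand{\curv}{\mathrm{curv}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\vmid}{v^{\mathrm{mid}}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Correlation Energy of a Dense Fermi Gas in the Thermodynamic Limit: Matching Bounds and the Next Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the correlation energy of a three-dimensional Fermi gas with mean-field interaction when the volume tends to infinity before the density $\rho$ does. If the interaction has a nonnegative, compactly supported Fourier transform, the correlation energy density equals the random phase approximation, of order $\rho^{-1/3}$, plus an explicit positive term of order $\rho^{-1}$, up to an error of $\rho^{-5/3}$ times a power of $\log\rho$. For this model only an upper bound at the first of these orders was known. We also justify the random phase approximation, with a power-law error, for Fourier transforms decaying like $|k|^{-a}$ with any $a>3$. The proof bounds the partition function at complex coupling by means of an auxiliary field. Subharmonicity in the coupling then gives the opposite inequality, so no correlated trial state is needed.
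\end{abstract}

\tableofcontents

\section{Introduction and Main Result}

Let $N$ spinless fermions move on the torus $\TTT_L:=\RRR^3/L\ZZZ^3$, and write $\rho:=N/L^3$ for their density. On the antisymmetric subspace of $L^2(\TTT_L^N)$ we study
\begin{equation}
H_N:=\hbar^2\sum_{j=1}^N(-\Delta_{x_j})+\rho^{-1}\sum_{i<j}V(x_i-x_j)\;,\qquad \hbar:=\rho^{-\frac13}\;,
\end{equation}
where $V(x):=L^{-3}\sum_{k\in\Lambda_L}\hat V(k)e^{ik\cdot x}$ and $\Lambda_L:=\frac{2\pi}{L}\ZZZ^3$.

\begin{assumption}\label{as:V}
The function $\hat V:\RRR^3\to[0,\infty)$ is continuous, even, and independent of $\rho$ and $L$. For some $a>3$ it satisfies $\hat V(k)\le C(1+|k|)^{-a}$.
\end{assumption}

Let $E_\GS$ be the lowest eigenvalue of $H_N$. Let $\psi_\FB$ be a Slater determinant of $N$ plane waves with the smallest possible momenta, and let $E_\FB$ be its energy. At fixed $\rho$ we set
\begin{equation}
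e_\FB:=\lim_{L\to\infty}\frac{E_\FB}{L^3}\;,\qquad
e_\GS^+:=\limsup_{L\to\infty}\frac{E_\GS}{L^3}\;,\qquad
e_\GS^-:=\liminf_{L\to\infty}\frac{E_\GS}{L^3}\;.
\end{equation}
Our subject is the correlation energy density $e_\GS^\pm-e_\FB$ as $\rho\to\infty$. With $\kF:=(6\pi^2\rho)^{1/3}$, the random phase approximation (RPA) of \cite{Mac50,BP53,GB57} predicts the value
\begin{equation}\label{eq:RPA}
\begin{aligned}
e_\RPA&:=\frac{\hbar^2\kF}{8\pi^4}\int_{\RRR^3}|k|\int_0^\infty F\big(Q^{(0)}_k(\mu)\big)\,\di\mu\,\di k\;,\\
F(x)&:=\log(1+x)-x\;,\qquad Q^{(0)}_k(\mu):=\frac{\hbar\kF\hat V(k)}{4\pi^2}\big(1-\mu\arctan\mu^{-1}\big)\;.
\end{aligned}
\end{equation}
Since $\hbar\kF=(6\pi^2)^{1/3}$, this is a constant times $\hbar$.

On a torus of fixed size, the analogue of \eqref{eq:RPA} was derived in \cite{BNPSS20,BNPSS21,BPSS23,CHN23a}, following \cite{HPR20}. The Coulomb interaction on a fixed torus was treated in \cite{CHN23b,CHN24}. In the thermodynamic limit, the work closest to the present one is that of Benedikter, Lill, Porta and Schlein \cite{BLPS26}. For $0\le\hat V\in C_0^\infty(\RRR^3)$ they proved the upper bound
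\begin{equation}\label{eq:BLPS}
e_\GS^+\le e_\FB+e_\RPA+o(\hbar)\;,
\end{equation}
and their proof gains a small power of $1/\log\rho$ in the error.

We prove the matching lower bound and identify the error in \eqref{eq:BLPS}. It comes from the curvature of the dispersion relation and is given to leading order by
\begin{equation}\label{eq:curv}
e_\curv:=\frac{\hbar^3}{384\pi^6}\int_{\RRR^3}|k|^3\,\hat V(k)\int_0^\infty\frac{Q^{(0)}_k(\mu)}{1+Q^{(0)}_k(\mu)}\,\frac{\di\mu}{(1+\mu^2)^2}\,\di k\;.
\end{equation}

\begin{theorem}[Main result]\label{thm:main}
Let $\hat V$ satisfy Assumption~\ref{as:V} and have compact support. There are an absolute constant $c_0$ and a constant $C_V$ such that, for all sufficiently large $\rho$,
\begin{equation}
\big|e_\GS^\pm-e_\FB-e_\RPA-e_\curv\big|\le C_V\,\hbar^5|\log\hbar|^{c_0}\;.
\end{equation}
\end{theorem}

\begin{theorem}[Interactions with polynomial decay]\label{thm:tail}
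Under Assumption~\ref{as:V} alone, for all sufficiently large $\rho$,
\begin{equation}
\big|e_\GS^\pm-e_\FB-e_\RPA-e_\curv\big|\le C_V\,\hbar^{5-\frac{32}{a+5}}|\log\hbar|^{c_0}\;.
\end{equation}
The right-hand side is $o(\hbar)$ for every $a>3$, and $o(\hbar^3)$ for $a>11$.
\end{theorem}

Unless $\hat V=0$, the term $e_\curv$ is a positive constant times $\hbar^3$. Hence the error in \eqref{eq:BLPS} is exactly of order $\hbar^3=\rho^{-1}$, and at high density the true energy lies strictly above $e_\FB+e_\RPA$. Power counting suggests that exchange diagrams contribute at order $\hbar^5$. We do not prove this, and we make no attempt to optimize $c_0$.

For Coulomb jellium in the thermodynamic limit, the exchange energy was established in \cite{GS94}. The recent preprint \cite{CMZ26} obtains the Gell-Mann--Brueckner formula through its constant term, without a rate, and \cite{Nak26} obtains the logarithmic term with a bounded remainder. Those results do not go beyond the order that corresponds to $e_\RPA$. Conversely, our theorems do not cover the Coulomb potential or other unbounded interactions.

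\medskip

The proof starts from the Hubbard--Stratonovich representation of the partition function $Z(\lambda)$ at complex coupling $\lambda$. The auxiliary field is removed from the one-particle evolution by a non-unitary similarity transformation, one frequency scale at a time. The resulting bound remains useful when an arbitrarily large real field is added. A contour deformation then gives an upper bound on $|Z(\lambda)|$ in a disc that touches $\lambda=0$. At $\lambda=1$ this is the lower bound on the energy. The bound is nearly attained close to $\lambda=0$ and $\log|Z|$ is subharmonic, so it is nearly attained at $\lambda=1$ too. This gives the upper bound on the energy.

Several ingredients have precedents. Auxiliary fields for forward scattering appear in \cite{FGM95,Kop97}, and such fields are viewed as random matrices in \cite{MPR97}. The removal of high frequencies before low ones follows the idea of \cite{GW93}. The commutator bounds of Section~\ref{sec:comm} are an operator form of the loop cancellation described in \cite{MCD98,NM98}. Lower bounds obtained from subharmonicity in a parameter are familiar from the theory of Lyapunov exponents \cite{Her83,SS91}.

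\medskip

Section~\ref{sec:setting} introduces the auxiliary field, and Section~\ref{sec:comm} estimates the commutators that arise. Section~\ref{sec:large} treats a fixed field, and Section~\ref{sec:int} integrates over fields. Theorems~\ref{thm:main} and~\ref{thm:tail} are proven in Sections~\ref{sec:proof} and~\ref{sec:tail}. Appendix~\ref{app} contains the random matrix estimate.

\paragraph{Notation.}
Below, $\eps$ is a small parameter and $\ell:=|\log\eps|$. The constants $C,c>0$ depend only on an upper bound for the Fourier transform of the interaction; in Sections~\ref{sec:ring} and~\ref{sec:tail} they may depend on $V$. We write $A\prec B$ if $A\le C\ell^{\,n}B$ for an absolute constant $n$. Estimates hold for small $\eps$, and for $L$ large depending on $\eps$ and on the interaction. The norms $\|\cdot\|$, $\|\cdot\|_\HS$ and $\|\cdot\|_2$ are the operator (or vector), Hilbert--Schmidt and $L^2(\TTT_L)$ norms. The number of points of $\Lambda_L$ in a difference of two bounded convex sets is $(L/2\pi)^3$ times its volume, up to $\cO(L^2)$. We use this without further comment to bound lattice sums by integrals.

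\section{Auxiliary Field Representation}\label{sec:setting}

\subsection{Rescaling}

We dilate lengths by $\kF$ and call the new side length $L$ again, so that $N=L^3/(6\pi^2)$. Let $f_p(x):=L^{-3/2}e^{ip\cdot x}$. Let $h:=-\Delta-1$, with eigenvalues $h_p=|p|^2-1$, and let $\gamma:=1(h\le0)$, with eigenvalues $\gamma_p$. For an even function $\hat W\ge0$, define
\begin{equation}
\HHH_0:=\sum_{j=1}^Nh_{x_j}-\tr(h\gamma)\;,\qquad
\UUU_W:=\frac1{2L^3}\sum_{k\in\Lambda_L\setminus\{0\}}\hat W(k)|\varrho_k|^2\;,\qquad
\varrho_k:=\sum_{j=1}^Ne^{ik\cdot x_j}\;.
\end{equation}
Both $\HHH_0$ and $\UUU_W$ are nonnegative. Let $E_W$ be the lowest eigenvalue of $\HHH_0+\UUU_W$, and let $\mathsf e_W^\pm$ be the upper and lower limits of $E_W/L^3$. The energy density of the Fermi ball converges to
\begin{equation}\label{eq:IW}
I_W:=\frac1{2(2\pi)^6}\int\hat W(k)\,\big|\{p:|p|\le1<|p+k|\}\big|\,\di k\le C\int|k|\hat W(k)\,\di k\;,
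\end{equation}
and $\HHH_0$ contributes nothing to this limit. For $\hat W(k)=\hbar\kF\hat V(\kF k)$, the operator $H_N$ is unitarily equivalent to $\hbar^2\kF^2(\HHH_0+\UUU_W)$ plus a constant. Therefore
\begin{equation}\label{eq:scaling}
e_\GS^\pm-e_\FB=\hbar^2\kF^5\,(\mathsf e_W^\pm-I_W)\;.
\end{equation}

With $\omega=\omega(k,p):=|p+k|^2-|p|^2$, define the Lindhard function and, for $\Re\lambda\ge0$, the ring sum:
\begin{equation}
\begin{aligned}
\Pi(k,\nu)&:=\frac1{(2\pi)^3}\int_{|p|\le1<|p+k|}\frac{2\omega}{\omega^2+\nu^2}\,\di p\;,\\
\Phi_W(\lambda)&:=\frac1{2(2\pi)^4}\int_{\RRR^3\times\RRR}\log\big(1+\lambda\hat W(k)\Pi(k,\nu)\big)\,\di k\,\di\nu\;.
\end{aligned}
\end{equation}
Integrating $\Pi$ over $\nu$ shows that $\Phi_W'(0)=I_W$. Both main theorems are deduced from the following statement.

\begin{theorem}[Accuracy of the ring sum]\label{thm:ring}
Let $\hat W$ be continuous, even and supported in $|k|\le\eps$, with $0\le\hat W\le W_*$. If $\eps$ is small depending on $W_*$, then $|\mathsf e_W^\pm-\Phi_W(1)|\prec\eps^8$, with a constant depending only on $W_*$.
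\end{theorem}

\begin{lemma}[Lindhard function]\label{lem:lind}
For $0<|k|\le1$ and $\mu>0$,
\begin{equation}
4\pi^2\,\Pi(k,2|k|\mu)=1-\mu\arctan\mu^{-1}-\frac{|k|^2+\cO(|k|^4)}{12(1+\mu^2)^2}\;.
\end{equation}
In particular, $0\le\Pi(k,\nu)\le C|k|^2/(|k|^2+\nu^2)$.
\end{lemma}

\begin{proof}
The integral defining $\Pi$ may be extended to all $|p|\le1$, because the added part is odd under $p\mapsto-p-k$. With $z=|k|/2$ this gives
\[
\Pi(k,2|k|\mu)=\frac{\varphi(z)}{16\pi^2z}\;,\qquad\varphi(z):=\Re\int_{-1}^1\frac{1-t^2}{t+z+i\mu}\,\di t\;.
\]
The function $\varphi$ is odd. Integration by parts yields $\varphi'(0)=4(1-\mu\arctan\mu^{-1})$ and $\varphi'''(z)=-8\Re\big(1-(z+i\mu)^2\big)^{-2}$. Hence $|\varphi^{(5)}(z)|\le C(1+\mu^2)^{-2}$ for $|z|\le\frac12$, and Taylor's formula gives the claim.
\end{proof}

\subsection{Partition Function at Complex Coupling}

Until the end of Section~\ref{sec:sub}, $\hat W$ is as in Theorem~\ref{thm:ring}, so that $I_W\le C\eps^4$. We set
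\begin{equation}
\beta:=\eps^{-24}\;,\qquad\cV:=\beta L^3\;,\qquad Z(\lambda):=\tr e^{-\beta(\HHH_0+\lambda\UUU_W)}\;.
\end{equation}
The trace is over the $N$-particle space. As $\UUU_W$ is bounded, $Z$ is an entire function. Sections~\ref{sec:comm}--\ref{sec:int} are devoted to the following bound.

\begin{proposition}[Bound at complex coupling]\label{prop:Z}
There is a number $\eta$ with $\eps^8\le\eta\prec\eps^8$ such that, for all $\lambda\in\CCC$ with $|\lambda-1|\le1$,
\begin{equation}
\cV^{-1}\log|Z(\lambda)|\le-\Re\Phi_W(\lambda)+\eta|\lambda|^2+C\eps^{12}\;.
\end{equation}
\end{proposition}

We will use the estimate
\begin{equation}\label{eq:entropy}
\tr e^{-t\HHH_0}\le\prod_{p\in\Lambda_L}\big(1+e^{-t|h_p|}\big)\le e^{CL^3/t}\qquad(1\le t\le\beta)\;,
\end{equation}
together with the next lemma.

\begin{lemma}[Trace of an evolution]\label{lem:trace}
Let $\mathbb S(\tau)$, $0\le\tau\le\beta$, be bounded $N$-particle operators that preserve smooth functions. Assume that $\mathbb S(0)=1$ and that $\partial_\tau\mathbb S=-\mathbb G(\tau)\mathbb S$ on smooth functions. If $\Re\mathbb G(\tau)\ge\frac12\HHH_0+g(\tau)$ for a continuous real function $g$, then
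\[
\log|\tr\mathbb S(\beta)|\le-\int_0^\beta g(\tau)\,\di\tau+C\beta^{-2}\cV\;.
\]
\end{lemma}

\begin{proof}
Let $E_1\le E_2\le\dots$ be the eigenvalues of $\HHH_0$. On the $n$-th exterior power of the $N$-particle space, the real part of the generator is at least $\sum_{i\le n}(\frac12E_i+g(\tau))$. By Gr\"onwall's lemma, the product of the $n$ largest singular values of $\mathbb S(\beta)$ is therefore at most $\prod_{i\le n}\exp(-\frac12\beta E_i-\int g)$. Such inequalities for all products imply the corresponding inequality for the sum \cite[Ch.~1]{Sim05}. Now apply \eqref{eq:entropy}.
\end{proof}

Fix a large frequency cutoff $\Omega$. Let $\cE$ be the finite-dimensional space of real functions
\[
\zeta(\tau,x)=\sum_{k,\nu}\hat\zeta(k,\nu)e^{i(k\cdot x+\nu\tau)}\;,
\]
where $k\in\Lambda_L\setminus\{0\}$ with $\hat W(k)>0$, and $\nu\in\frac{2\pi}\beta\ZZZ$ with $|\nu|\le\Omega$. On its complexification $\cE_\CCC$, let $\zeta\cdot\zeta':=\int_0^\beta\int_{\TTT_L}\zeta\zeta'$ be the bilinear product, and let $|\zeta|$ be the $L^2$ norm. For $\zeta\in\cE_\CCC$, let $v_\zeta$ be the function with Fourier coefficients $i\hat W(k)^{1/2}\hat\zeta(k,\nu)$. Let $U$ solve $\partial_\tau U=-(h+v_\zeta(\tau))U$ with $U(0)=1$, and set
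\begin{equation}
D(\zeta):=e^{\beta\tr(h\gamma)}\,\tr U(\beta)^{\otimes N}\;,
\end{equation}
with the trace again taken over antisymmetric functions.

By the Feynman--Kac formula, $D(\zeta)=\int e^{-i\zeta\cdot\phi_X}\,\di\mathbb W(X)$. Here $\mathbb W$ is a finite signed measure on continuous paths $X:[0,\beta]\to\TTT_L^N$. The vector $\phi_X\in\cE$ is the projection of the particle density along $X$, multiplied by $\hat W^{1/2}$ in Fourier space. In particular $D$ is entire, and it is bounded on sets where $\operatorname{Im}\zeta$ is bounded. By Parseval's identity, $\frac12|\phi_X|^2$ increases to $\int_0^\beta\UUU_W(X(\tau))\,\di\tau$ as $\Omega\to\infty$. Gaussian integration and dominated convergence therefore give, for $z:=1/\lambda$ with $\Re z>0$,
\begin{equation}\label{eq:HS}
Z(\lambda)=\lim_{\Omega\to\infty}Z_\Omega(\lambda)\;,\qquad
Z_\Omega(\lambda):=\Big(\frac z{2\pi}\Big)^{\frac12\dim\cE}\int_\cE e^{-\frac z2\zeta\cdot\zeta}D(\zeta)\,\di\zeta\;.
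\end{equation}
All estimates below, including the required size of $L$, are uniform in $\Omega$.

\subsection{Frequency Scales and Regular Fields}

Let $s_j:=2^j/\beta$ for $0\le j\le J$, where $J$ is defined by $\beta^3\le s_J<2\beta^3$. Thus $J\le C\ell$. We take $\Omega\ge s_J$ and split
\begin{equation}
v_\zeta=v^0+\vmid-\partial_\tau b\;.
\end{equation}
The functions $v^0$, $\vmid$ and $b$ contain the frequencies $\nu=0$, $0<|\nu|\le s_J$ and $|\nu|>s_J$, respectively.

Fix an even function $\chi\in C_0^\infty(\RRR;[0,1])$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put $g_j(\nu,\omega):=1(0<|\nu|\le s_j)\,\chi(\omega/s_j)$. For $q\in\RRR^3$, define one-particle operators $Y_j^q(\tau)$ and $X_j^q(\tau)$, both linear in $\zeta$, by
\begin{equation}\label{eq:XY}
\begin{aligned}
\langle f_{p+k},Y_j^qf_p\rangle&:=\sum_\nu\hat v_\zeta(k,\nu)e^{i\nu\tau}\,g_j(\nu,\omega)\;,\\
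\langle f_{p+k},X_j^qf_p\rangle&:=-\sum_\nu\hat v_\zeta(k,\nu)e^{i\nu\tau}\,\frac{(g_j-g_{j-1})(\nu,\omega)}{i\nu+\omega}\;,
\end{aligned}
\qquad\omega=\omega(k,p+q)\;.
\end{equation}
We omit the superscript when $q=0$. Then $Y_0=0$, the operator $Y_J$ agrees with $\vmid$ on momenta $|p|\le2\beta$, and
\begin{equation}\label{eq:homol}
\partial_\tau X_j+[h,X_j]=-(Y_j-Y_{j-1})\;.
\end{equation}

Let $T_y$ be translation by $y\in\RRR^3$. For $1\le j\le J$, a \emph{$j$-factor} is an operator
\begin{equation}
F=(s_j/\eps)^{|\alpha|}\,T_y(\partial_q^\alpha O^q)T_y^*\;,\qquad O\in\{X_j,\ s_j^{-1}Y_j,\ s_j^{-1}Y_{j-1}\}\;,
\end{equation}
where $|\alpha|\le8$ and $|q|\le8\min\{\eps,s_j/\eps\}$. We have $\partial_q\omega=2k$, and $|i\nu+\omega|\ge s_j/2$ wherever $g_j\ne g_{j-1}$. Hence
\begin{equation}\label{eq:symbol}
\begin{aligned}
\langle f_{p+k},Ff_p\rangle&=\sum_\nu\hat v_\zeta(k,\nu)e^{i\nu\tau-ik\cdot y}\,m(k,\nu,p+q)\;,\\
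|m(k,\nu,p)|&\le Cs_j^{-1}\,1\big(0<|\nu|\le s_j,\ |\omega(k,p)|\le2s_j\big)\;.
\end{aligned}
\end{equation}
Thus a $j$-factor changes the momentum by at most $\eps$, and the energy $h_p$ by at most $18s_j$.

For $n\ge0$ let $A_n:=\{p:n\eps\le|p|<(n+1)\eps\}$, and let $1_{A_n}$ be the corresponding projection. We set
\begin{equation}
\fa_n:=\Big(\frac\eps{n+1}\Big)^{\frac12}\;,\qquad\fa(p):=\fa_n\quad\text{for }p\in A_n\;.
\end{equation}
Then $\fa(p)^2$ is comparable to $\eps^2/(|p|+\eps)$. In particular $\fa(p)\le C\eps$ near the Fermi surface.

\begin{definition}
A field $\zeta\in\cE_\CCC$ is \emph{$r$-regular} if
\begin{equation}\label{eq:R1}
\|v^0\|_\infty\le r\beta^{-\frac12}\;,\qquad\|\vmid\|_\infty\le r\beta^{\frac32}\;,\qquad\|\nabla b\|_\infty\le r\beta^{-\frac32}\;,
\end{equation}
and if, for all $j$-factors $F$ with $1\le j\le J$, all $\tau$, and all $n\le2\beta/\eps$,
\begin{equation}\label{eq:R2}
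\|F(\tau)1_{A_n}\|\le r\ell^2\fa_n\;.
\end{equation}
\end{definition}

The $r$-regular fields form a compact, convex, symmetric set. The following lemma is proven in Appendix~\ref{app}.

\begin{lemma}[Probability of regular fields]\label{lem:prob}
Let $\xi$ be a standard Gaussian vector in $\cE$, and let $\sM$ be a Fourier multiplier on $\cE_\CCC$ with $\|\sM\|\le r$. Then $4\sM\xi$ is $r$-regular with probability at least $e^{-CL^3}$.
\end{lemma}

\section{Commutator Bounds}\label{sec:comm}

The similarity transformation will produce the nested commutators
\begin{equation}
K_m(Y):=[\cdots[[Y,X_{j_1}],X_{j_2}],\dots,X_{j_m}]\;,\qquad j_1\ge j_2\ge\dots\ge j_m\;.
\end{equation}
The ordering of the scales is essential for the following estimates.

\begin{proposition}[Nested commutators]\label{prop:comm}
Let $\zeta$ be $r$-regular with $r\le\sqrt2$. Let $u\in\cE$, $1\le m\le300$, and $Y\in\{Y_{j_1},Y_{j_1-1}\}$. Then, for every $\tau$,
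\begin{align}
\|K_m(Y)f_p\|&\prec r^2\eps^2\fa(p)^2&&\text{for }|p|\le\beta\;,\label{eq:Ka}\\
|\tr\gamma K_m(Y)|&\prec r^4\eps^8L^3&&\text{for }m\ge3\;,\label{eq:Kb}\\
|\tr\gamma K_m(v_u)|&\prec r^2\eps^4L^{\frac32}\|v_u(\tau)\|_2&&\text{for }m\ge2\;.\label{eq:Kc}
\end{align}
Moreover, the cubic polynomial $\zeta\mapsto\int_0^\beta\tr\gamma K_2(Y)\,\di\tau$ has a gradient of norm $\prec r^2\eps^4\cV^{1/2}$ at $\zeta$.
\end{proposition}

\subsection{Gain from a Commutator}

We call a family $(X^q)_{q\in\RRR^3}$ \emph{covariant} if $\langle f_{p+k},X^qf_p\rangle=x(k,p+q)$, where $x(k,\cdot)$ is smooth with bounded derivatives and vanishes for $|k|>2\eps$. The families \eqref{eq:XY} are covariant. So are the constant family $v_u$ and the commutator of any two of these.

\begin{lemma}[Commutator formula]\label{lem:formula}
There are complex measures $\mu_\alpha$, $1\le|\alpha|\le4$, on $\RRR^3\times\{|q'|\le4\eps\}$, of total variation at most $C$, such that all covariant families satisfy
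\begin{equation}\label{eq:formula}
[X^q,Y^q]=\sum_{1\le|\alpha|\le4}\eps^{|\alpha|}\int\Big((\partial^\alpha X)^{q+q'}\,T_yY^qT_y^*-(\partial^\alpha Y)^{q+q'}\,T_yX^qT_y^*\Big)\,\di\mu_\alpha(y,q')\;.
\end{equation}
\end{lemma}

\begin{proof}
We first construct measures such that, for every smooth $g$ and all $|l|\le2\eps$,
\begin{equation}\label{eq:scalar}
g(l)-g(0)=\sum_{1\le|\alpha|\le4}\eps^{|\alpha|}\int e^{-il\cdot y}\,\partial^\alpha g(q')\,\di\mu_\alpha(y,q')\;.
\end{equation}
By scaling we may take $\eps=1$. Put $G(l):=\chi(|l|/2)(g(l)-g(0))$. Fourier inversion gives
\[
G(l)=\frac1{(2\pi)^3}\int\frac{e^{i(q'-l)\cdot y}}{(1+|y|^2)^2}\,(1-\Delta)^2G(q')\,\di y\,\di q'\;.
\]
We expand $(1-\Delta)^2G$ by the product rule. Where $g$ is not differentiated, we insert $g(q')-g(0)=\int_0^1q'\cdot\nabla g(tq')\,\di t$. This proves \eqref{eq:scalar}.

It suffices to prove \eqref{eq:formula} for $q=0$. Let $x$ and $\tilde x$ denote the matrix elements of $X$ and $Y$. Then
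\[
\langle f_{p+n},[X,Y]f_p\rangle=\sum_{k+l=n}\Big(\big(x(k,p+l)-x(k,p)\big)\tilde x(l,p)-\big(\tilde x(l,p+k)-\tilde x(l,p)\big)x(k,p)\Big)\;.
\]
Apply \eqref{eq:scalar} to the differences. In the first one, take $g(t)=x(k,p+l-t)$ and use $g(0)-g(l)$; in the second one, take $g(t)=\tilde x(l,p+k-t)$ and use $g(0)-g(k)$. The factor $e^{-il\cdot y}\tilde x(l,p)$ is the matrix element of $T_yYT_y^*$. After replacing $q'$ by $-q'$ and absorbing signs into $\mu_\alpha$, we obtain \eqref{eq:formula}.
\end{proof}

A \emph{superposition of mass} $M$ is an integral against a complex measure of total variation at most $M$, where the measure does not depend on $\tau$, $\zeta$ or $u$. Let
\begin{equation}
\theta_j:=\min\{1,\eps^2/s_j\}\;,\qquad\text{so that}\quad s_j\theta_j\le\eps^2\;.
\end{equation}

\begin{lemma}[Expansion into factors]\label{lem:factors}
Let $\theta:=\theta_{j_1}$ if $m=1$, and $\theta:=\theta_{j_1}\theta_{j_2}$ if $2\le m\le300$. For $Y\in\{Y_{j_1},Y_{j_1-1}\}$, the operator $K_m(Y)$ is a superposition of mass $Cs_{j_1}\theta$ of products of $m+1$ factors, whose scales are $j_1,j_1,j_2,\dots,j_m$ in some order. The operator $K_m(v_u)$ is a superposition of mass $C\theta$ of such products, with one $j_1$-factor replaced by a translate of $v_u$.
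\end{lemma}

\begin{proof}
If $s_{j_1}\ge\eps^2$, apply Lemma~\ref{lem:formula} to the innermost commutator. Each operation $\eps\partial_q$ on a factor of scale $j$ produces a coefficient $\eps^2/s_j$, and at least one such operation occurs. This gives $\theta_{j_1}$. If also $s_{j_2}\ge\eps^2$, apply the lemma to the second commutator, and differentiate the first representation by the product rule. Since $s_{j_1}\ge s_{j_2}$, each new derivative produces a coefficient of at most $\theta_{j_2}$. Altogether there are at most eight derivatives, and the shifts are at most $8\eps$. They affect only scales with $s_j\ge\eps^2$, as the definition of a factor requires. All other commutators are written as differences of products.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:comm}}

A factor maps momenta in $A_n$ into $A_{n-1}\cup A_n\cup A_{n+1}$. So \eqref{eq:R2} implies, for a product of $m\le301$ factors or adjoints of factors,
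\begin{equation}\label{eq:prod}
\|F_1\cdots F_m1_{A_n}\|\prec(r\fa_n)^m\qquad\text{for }n\eps\le\tfrac32\beta\;.
\end{equation}
This remains true if projections commuting with $-i\nabla$ are inserted between the factors. Lemma~\ref{lem:factors} and $s_{j_1}\theta_{j_1}\le\eps^2$ now give \eqref{eq:Ka}.

For the traces, we use
\begin{equation}
\tr\gamma K_m(Y)=\tr\big(K_{m-1}(Y)[X_{j_m},\gamma]\big)\;,
\end{equation}
and likewise for $v_u$. Let $\Theta_j:=1(|h|\le C\min\{s_j,\eps\})$, with a large absolute constant $C$. The rank of $\Theta_j$ is at most $Cs_jL^3$. The commutator $[X_j,\gamma]$ only connects momenta on opposite sides of the Fermi surface, so it equals $\Theta_j[X_j,\gamma]\Theta_j$. Consequently
\begin{equation}\label{eq:shell}
\tr\big|[X_j,\gamma]\big|\prec r\eps s_jL^3\;,\qquad\|[X_j,\gamma]\|_\HS\prec r\eps\,(s_jL^3)^{\frac12}\;.
\end{equation}
Up to $301$ factors of scale at most $j_1$, applied to the range of $[X_{j_m},\gamma]$, lead into the range of $\Theta_{j_1}$. Near the Fermi surface, each factor has norm $\prec r\eps$.

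For $m\ge3$, Lemma~\ref{lem:factors} applied to $K_{m-1}(Y)$ gives
\[
|\tr\gamma K_m(Y)|\prec s_{j_1}\theta_{j_1}\theta_{j_2}(r\eps)^{m+1}s_{j_m}L^3\prec\eps^4(r\eps)^4L^3\;,
\]
because $s_{j_m}\le s_{j_2}$. This is \eqref{eq:Kb}.

Next, $\|v_uf_p\|=L^{-3/2}\|v_u\|_2$ implies $\|v_u\Theta_{j_1}\|_\HS\le Cs_{j_1}^{1/2}\|v_u\|_2$. We estimate $v_u\Theta_{j_1}$ and $[X_{j_m},\gamma]$ in Hilbert--Schmidt norm, and all other factors in operator norm. For $m\ge2$ this yields
\[
|\tr\gamma K_m(v_u)|\prec\theta_{j_1}(r\eps)^m(s_{j_1}s_{j_m})^{\frac12}L^{\frac32}\|v_u\|_2\prec\eps^2(r\eps)^2L^{\frac32}\|v_u\|_2\;,
\]
which is \eqref{eq:Kc}.

Finally, differentiate $\int\tr([Y,X_{j_1}][X_{j_2},\gamma])\,\di\tau$ in an arbitrary direction $\zeta'\in\cE_\CCC$. One of the three factors is then replaced by a $j$-factor $F'$ built from $\zeta'$. By \eqref{eq:symbol} and Parseval's identity, $\int_0^\beta\|F'f_p\|^2\,\di\tau\le Cs_j^{-2}L^{-3}|\zeta'|^2$. Hence
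\[
\int_0^\beta\|F'\Theta_j\|_\HS^2\,\di\tau\le Cs_j^{-1}|\zeta'|^2\;.
\]
The inner commutator is a superposition of mass $C\eps^2$. If $F'$ is one of its factors, the Cauchy--Schwarz inequality and \eqref{eq:shell} give the bound
\[
\prec\eps^2\cdot r\eps\cdot s_{j_1}^{-\frac12}|\zeta'|\cdot r\eps\,(s_{j_2}\cV)^{\frac12}\;.
\]
If $F'$ replaces $X_{j_2}$, they give $\prec\eps^2(r\eps)^2(s_{j_2}\cV)^{1/2}s_{j_2}^{-1/2}|\zeta'|$. Both expressions are at most $r^2\eps^4\cV^{1/2}|\zeta'|$. \qed

\section{Bound for Large Fields}\label{sec:large}

Let $Q$ be the Fourier multiplier on $\cE_\CCC$ given by
\begin{equation}
Q(k,\nu):=\hat W(k)\,\Pi_L(k,\nu)\,1(0<|\nu|\le s_J)\;,\qquad
\Pi_L(k,\nu):=\frac1{L^3}\sum_{|p|\le1<|p+k|}\frac{2\omega}{\omega^2+\nu^2}\;.
\end{equation}
It is real and even. As $L\to\infty$, we have $\Pi_L\to\Pi$ uniformly in $|k|\le\eps$ and $|\nu|\ge1/\beta$. So Lemma~\ref{lem:lind} gives $0\le Q\le C$. The point of the next proposition is that the real field $u$ is unrestricted.

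\begin{proposition}[Regular field plus real field]\label{prop:large}
There are a homogeneous cubic polynomial $\cC$ on $\cE_\CCC$ and a number $\eta\prec\eps^8$ with the following property. Let $\eps^4\le r\le\sqrt2$, let $\zeta$ be $r$-regular, and let $u\in\cE$. Then $|\nabla\cC(\zeta)|^2\le r^4\eta\cV$, and
\begin{equation}\label{eq:large}
\log|D(\zeta+u)|\le-\Re\Big(\tfrac12\zeta\cdot Q\zeta+u\cdot Q\zeta+\cC(\zeta)\Big)+\tfrac18|u|^2+(r^4\eta+C\eps^{12})\cV\;.
\end{equation}
\end{proposition}

\subsection{Similarity Transformation}

Let $P$ be the projection onto $|p|\le\beta$. We write $X_j^P:=PX_jP$, $Y_j^P:=PY_jP$ and $\sd_j:=[\,\cdot\,,X_j^P]$, and we define
\begin{equation}
S(\tau):=e^{X_J^P(\tau)}\cdots e^{X_1^P(\tau)}\;.
\end{equation}
We conjugate $\partial_\tau+h+v_{\zeta+u}$ first with $e^b$ and then with $S$. The first conjugation gives
\[
\partial_\tau+h+\vmid+v_u+\cY\;,\qquad\cY:=v^0-\nabla\cdot(\nabla b)-(\nabla b)\cdot\nabla-(\nabla b)^2\;,
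\]
where $\nabla b$ acts by multiplication. For the second, \eqref{eq:homol} implies
\begin{align*}
e^{-X_j^P}(\partial_\tau+h+Y_j^P)e^{X_j^P}&=\partial_\tau+h+e^{\sd_j}Y_j^P-\int_0^1e^{t\sd_j}(Y_j^P-Y_{j-1}^P)\,\di t\\
&=\partial_\tau+h+Y_{j-1}^P+\sum_{m\ge1}\frac{\sd_j^m(mY_j^P+Y_{j-1}^P)}{(m+1)!}\;.
\end{align*}
We apply this for $j=J,\dots,1$, using $Y_J^P=P\vmid P$ and $Y_0=0$. The transformed operator is $\partial_\tau+h+\cB$, where $\cB:=\cB_1+\cB_2+\cB_3+\cB_4$ and
\begin{equation}
\begin{aligned}
\cB_1&:=\sum_{j=1}^Je^{\sd_1}\cdots e^{\sd_{j-1}}\sum_{m\ge1}\frac{\sd_j^m(mY_j^P+Y_{j-1}^P)}{(m+1)!}\;,&\qquad\cB_2&:=S^{-1}v_uS\;,\\
\cB_3&:=S^{-1}(\vmid-P\vmid P)S\;,&\qquad\cB_4&:=S^{-1}\cY S\;.
\end{aligned}
\end{equation}
Since $e^bS$ is $\beta$-periodic, the new evolution over $[0,\beta]$ is similar to $U(\beta)$. Thus $D(\zeta+u)=\tr\mathbb S(\beta)$, where $\mathbb S$ is generated as in Lemma~\ref{lem:trace} by
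\begin{equation}\label{eq:G}
\mathbb G(\tau):=\HHH_0+\sum_{j=1}^N\cB(\tau)_{x_j}\;.
\end{equation}

Because $S^{-1}YS=e^{\sd_1}\cdots e^{\sd_J}Y$, each of $\cB_1,\cB_2,\cB_3$ is a series of nested commutators with non-increasing scales and coefficients in $[0,1]$. We write $K_m^P$ for $K_m$ with all $X_j$ and $Y_j$ replaced by their projected versions. Let $\cB_{\rm lead}$ consist of the terms of $\cB_1$ with one or two commutators, and the terms of $\cB_2$ with exactly one commutator.

\subsection{Error Bounds}

\begin{lemma}[Reduction to the leading terms]\label{lem:form}
Let $\psi$ be a smooth normalized $N$-particle state with one-particle density matrix $\gamma_\psi$, and let $\cT:=\langle\psi,\HHH_0\psi\rangle$. Under the assumptions of Proposition~\ref{prop:large}, with $\eta\prec\eps^8$,
\[
\big|\Re\tr\gamma_\psi\cB-\Re\tr\gamma\cB_{\rm lead}\big|\le\tfrac12\cT+C\ell^{-1}\|v_u(\tau)\|_2^2+(r^4\eta+C\eps^{12})L^3\;.
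\]
\end{lemma}

\begin{proof}
\emph{Terms of high order.} By \eqref{eq:R2} we have $2\sum_j\|X_j^P\|\le\eps^{1/3}$ and $\|Y_j^P\|\le\beta^3$. So the terms of $\cB_1$ and $\cB_3$ with more than $300$ commutators have total operator norm at most $CJ\eps^{100}\beta^3\le\eps^{12}$. They contribute at most $\eps^{12}N$. Since $\|v_uP\|_\HS\le C\beta^{3/2}\|v_u\|_2$, the corresponding terms of $\cB_2$ have Hilbert--Schmidt norm at most $C\eps^{64}\|v_u\|_2$. They contribute at most $C\eps^{64}N^{1/2}\|v_u\|_2$. The number of remaining terms is at most $CJ^{300}\prec1$, so they can be estimated one by one.

\smallskip
\emph{The term $\cB_4$.} By \eqref{eq:R1} and $\beta^{-1/2}=\eps^{12}$, we have
\[
|\langle f,\cY f\rangle|\le C\eps^{12}\langle f,(1-\Delta)f\rangle\;,\qquad\|\cY P\|+\|P\cY\|\le C\eps^{12}\;.
\]
As $S^{\pm1}-1=P(S^{\pm1}-1)P$, it follows that $\|\cB_4-\cY\|\le C\eps^{12}$. Hence $|\tr\gamma_\psi\cB_4|\le C\eps^{12}(\cT+L^3)$.

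\smallskip
\emph{Terms near the momentum cutoff.} If an operator $O$ only connects momenta with $|p|\ge\beta/2$, then $|\tr\gamma_\psi O|\le C\beta^{-2}\|O\|\cT$. This applies to the remaining terms of $\cB_3$, whose norms are at most $C\beta^{3/2}$. It also applies to $K_m^P(Y)1(|p|>\frac34\beta)$ for each remaining term of $\cB_1$. Indeed, writing out the commutators and using \eqref{eq:prod}, this operator has norm $\prec s_J\eps^2/\beta\prec\eps^2\beta^2$. All these terms together contribute at most $\eps\cT$.

\smallskip
\emph{Bulk terms of $\cB_1$.} Let $\Gamma:=\gamma_\psi-\gamma$, $\sigma:=r^2\eps^4$ and $w:=\max\{|h|,\sigma\}$. From $0\le\gamma_\psi\le1$ we get $\langle f_p,\Gamma^2f_p\rangle\le|\langle f_p,\Gamma f_p\rangle|\le1$, as in \cite{FLLS13}. Also $\cT=\sum_p|h_p||\langle f_p,\Gamma f_p\rangle|$. Therefore $\tr w\Gamma^2\le\cT+C\sigma^2L^3$, and
\begin{equation}\label{eq:Gamma}
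|\tr\Gamma O|\le(\cT+C\sigma^2L^3)^{\frac12}\,\|Ow^{-\frac12}\|_\HS\;.
\end{equation}
Since $\sigma$ and $\beta$ lie between fixed powers of $\eps$, radial integration gives
\begin{equation}\label{eq:sums}
\frac1{L^3}\sum_{|p|\le2\beta}\frac{\fa(p)^2}{w_p}\prec\eps^2\;,\qquad\frac1{L^3}\sum_{|p|\le2\beta}\frac{\fa(p)^4}{w_p}\prec\eps^4\;.
\end{equation}
The projections $P$ play no role in $O:=K_m^P(Y)1(|p|\le\frac34\beta)$. By \eqref{eq:Ka} and \eqref{eq:sums}, $\|Ow^{-1/2}\|_\HS^2\prec r^4\eps^8L^3$. This controls $\tr\Gamma O$ through \eqref{eq:Gamma}. The other part, $\tr\gamma O=\tr\gamma K_m(Y)$, belongs to $\tr\gamma\cB_{\rm lead}$ if $m\le2$. For $m\ge3$ it is bounded by \eqref{eq:Kb}.

\smallskip
\emph{Terms of $\cB_2$.} The term without commutators is $v_u$. It is anti-self-adjoint because $u$ is real, so $\Re\tr\gamma_\psi v_u=0$. For the other terms we again split $\gamma_\psi=\gamma+\Gamma$. The trace against $\gamma$ belongs to $\tr\gamma\cB_{\rm lead}$ if $m=1$, and is bounded by \eqref{eq:Kc} if $m\ge2$.

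Consider the trace against $\Gamma$ for $m=1$. By \eqref{eq:prod} and \eqref{eq:sums},
\[
\|X_j^Pv_uw^{-\frac12}\|_\HS^2\prec\frac{\|v_u\|_2^2}{L^3}\sum_{|p|\le2\beta}\frac{\fa(p)^2}{w_p}\prec\eps^2\|v_u\|_2^2\;.
\]
The product $v_uX_j^P$ is treated in the same way after taking the adjoint inside the trace.

For $m\ge2$, we write out the commutators. In each product applied to $1_{A_n}$, the operator $v_u$ acts on a set of momenta of volume at most $C\eps^3(n+1)^2$. There are also at least two factors. Hence
\[
\|K_m^P(v_u)w^{-\frac12}\|_\HS^2\prec r^4\|v_u\|_2^2\sum_{n\le2\beta/\eps}\frac{\eps^3(n+1)^2\fa_n^4}{\inf_{A_n}w}\prec r^4\Big(\eps^4+\frac{\eps^5}\sigma\Big)\|v_u\|_2^2\prec\eps\|v_u\|_2^2\;.
\]
The term $\eps^5/\sigma$ comes from the boundedly many annuli within distance $3\eps$ of the Fermi surface. On all other annuli, $w$ varies by a bounded factor, so \eqref{eq:sums} applies.

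We insert these bounds into \eqref{eq:Gamma}. Recalling that $\sigma^2=r^4\eps^8$, the lemma follows from the inequality $2xy\le tx^2+y^2/t$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:large}}

We apply Lemma~\ref{lem:trace} to \eqref{eq:G}, using Lemma~\ref{lem:form} and $\int_0^\beta\|v_u\|_2^2\,\di\tau\le W_*|u|^2$. This gives \eqref{eq:large} with the bracket replaced by $\int_0^\beta\tr\gamma\cB_{\rm lead}\,\di\tau$. It remains to evaluate this integral, in which the projections $P$ can be dropped.

Let $\cC(\zeta)$ be the contribution of the terms with two commutators. Its gradient is bounded by Proposition~\ref{prop:comm}. The terms with one commutator are
\[
\frac12\sum_j[Y_j+Y_{j-1},X_j]+\sum_j[v_u,X_j]\;.
\]
We use $\tr\gamma[Y,X]=\sum_{p,p'}(\gamma_p-\gamma_{p'})\langle f_p,Yf_{p'}\rangle\langle f_{p'},Xf_p\rangle$ and \eqref{eq:XY}. The sums over $j$ telescope:
\[
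\sum_j(g_j+g_{j-1})(g_j-g_{j-1})=g_J^2\;,\qquad\sum_j(g_j-g_{j-1})=g_J\;.
\]
Both equal $1(0<|\nu|\le s_J)$ whenever $\gamma_p\ne\gamma_{p+k}$. The two contributions are therefore
\[
\beta\sum_k\sum_{0<|\nu|\le s_J}\hat W(k)\,\big(\tfrac12\hat\zeta+\hat u\big)(-k,-\nu)\,\hat\zeta(k,\nu)\sum_p\frac{\gamma_p-\gamma_{p+k}}{i\nu+\omega(k,p)}\;.
\]
Substituting $p\mapsto-p-k$ in the terms with $\gamma_{p+k}=1$ shows that the last sum is $L^3\Pi_L(k,\nu)$. So the whole expression equals $\frac12\zeta\cdot Q\zeta+u\cdot Q\zeta$. \qed

\section{Integration over the Auxiliary Field}\label{sec:int}

In this section we prove Proposition~\ref{prop:Z}. Suppose first that $|\lambda|\le\eps^8$. Lemma~\ref{lem:trace} gives $\log|Z(\lambda)|\le C\beta^{-2}\cV$, and $|\Phi_W(\lambda)|\le|\lambda|I_W\le C\eps^{12}$. The claim follows in this case. From now on $r:=|\lambda|^{1/2}\in[\eps^4,\sqrt2]$. The condition $|\lambda-1|\le1$ means that $z=1/\lambda$ satisfies $\Re z\ge\frac12$.

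\subsection{Deformation of the Contour}

Write $(z+Q)^{1/2}=\sA+i\sB$ with real Fourier multipliers $\sA,\sB$, and let $\sM:=(z+Q)^{-1/2}$. Then
\begin{equation}
|\sB|\le\sA\;,\qquad\|\sA\|^2\le Cr^{-2}\;,\qquad\|\sM\|\le r\;.
\end{equation}
The set $\cK:=\{\xi\in\cE:\sM\xi\text{ is $r$-regular}\}$ is compact, convex and symmetric. Let $\pi:\cE\to\cK$ be the nearest-point projection. It is odd and $1$-Lipschitz. The map $\xi-\pi(\xi)$ is the gradient of the convex function $\frac12\dist(\xi,\cK)^2$. Its derivative $\sN$ is symmetric with $0\le\sN\le1$ almost everywhere.

In \eqref{eq:HS} we replace $\cE$ by the contour
\begin{equation}
\xi\mapsto\zeta+u\;,\qquad\zeta:=\sM\pi(\xi)\;,\qquad u:=\sA^{-1}(\xi-\pi(\xi))\;.
\end{equation}
Here $\zeta$ is $r$-regular and $u$ is real. This map differs from the parametrization $\sA^{-1}\xi$ of $\cE$ by a bounded Lipschitz function. The integrand is entire, with Gaussian decay when the imaginary part is bounded. So the integral does not change. For smooth deformations this is Stokes' theorem, and the Lipschitz case follows by mollification and dominated convergence.

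The derivative of the contour is $\sM(1+i\sB\sA^{-1}\sN)$. The singular values of $\sB\sA^{-1}\sN$ are at most those of $\sN$, so Weyl's inequality \cite[Ch.~1]{Sim05} gives
\[
|\det(1+i\sB\sA^{-1}\sN)|\le\det(1+\sN)\;.
\]
The right-hand side is the Jacobian of $\xi\mapsto\xi':=2\xi-\pi(\xi)$. This is a bi-Lipschitz bijection of $\cE$ with $\pi(\xi')=\pi(\xi)$, and we use $\xi'$ as the integration variable. We abbreviate $\pi=\pi(\xi')$ and $y:=\xi'-\pi$, so that $\sA u=y/2$. Then
\[
-\Re\Big(\frac z2(\zeta+u)\cdot(\zeta+u)+\frac12\zeta\cdot Q\zeta+u\cdot Q\zeta\Big)+\frac18|u|^2\le-\frac12|\pi|^2-\frac12\pi\cdot y-\frac18|u|^2\;.
\]
We have $\frac18|u|^2\ge\frac\kappa2|y|^2$ with $\kappa:=cr^2\le\frac13$. So the right-hand side is at most
\[
-\tfrac12|\xi'|^2+\tfrac12\big(\pi\cdot y+(1-\kappa)|y|^2\big)\;.
\]

Let $d(\xi'):=\dist(\xi',\frac14\cK)$. If $y\neq0$, it is an outer normal to $\cK$ at $\pi$. Hence $\pi\cdot y\ge0$ and $d\ge|y|+\frac34\pi\cdot y/|y|$. It follows that $d^2\ge|y|^2+\frac32\pi\cdot y$, and therefore $\pi\cdot y+(1-\kappa)|y|^2\le(1-\kappa)d^2$. With Proposition~\ref{prop:large} we arrive at
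\begin{equation}\label{eq:contour}
|Z_\Omega(\lambda)|\le|\det(1+\lambda Q)|^{-\frac12}\,e^{(r^4\eta+C\eps^{12})\cV}\;\EEE\exp\Big(\frac{1-\kappa}2d^2+\Psi\Big)\;.
\end{equation}
Here $\xi'$ is a standard Gaussian vector in $\cE$, and $\Psi(\xi'):=-\Re\cC(\sM\pi(\xi'))$.

\subsection{Proof of Proposition~\ref{prop:Z}}

We use Gaussian concentration \cite{Led01}: a function $f$ with Lipschitz constant $M$ satisfies $\EEE e^{t(f-\EEE f)}\le e^{t^2M^2/2}$ for all real $t$. We apply H\"older's inequality in \eqref{eq:contour}, with exponent $(1-\frac\kappa2)/(1-\kappa)$ and conjugate exponent $t\le2/\kappa$.

The function $\Psi$ is odd, so it has mean zero. By Proposition~\ref{prop:large} and the convexity of $\cK$, the square of its Lipschitz constant is at most $r^6\eta\cV$. Hence
\[
t^{-1}\log\EEE e^{t\Psi}\le\kappa^{-1}r^6\eta\cV\le Cr^4\eta\cV\;.
\]
The function $d$ is $1$-Lipschitz. By Lemma~\ref{lem:prob} and concentration,
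\[
e^{-CL^3}\le\PPP(d=0)\le e^{-(\EEE d)^2/2}\;,
\]
so $(\EEE d)^2\le CL^3$. Moreover $d^2\le(1+\frac\kappa4)(d-\EEE d)_+^2+(1+\frac4\kappa)(\EEE d)^2$, and $\PPP(d-\EEE d>x)\le e^{-x^2/2}$. Integrating this tail bound gives
\[
\log\EEE\exp\Big(\frac{1-\kappa/2}2d^2\Big)\le\log\frac4\kappa+\frac{CL^3}\kappa\le C\eps^{16}\cV\;,
\]
where we used $\kappa\ge c\eps^8$ and $L^3=\eps^{24}\cV$.

It remains to evaluate the determinant. As $L\to\infty$, uniformly in $\lambda$,
\[
\frac1{2\cV}\log|\det(1+\lambda Q)|\to\frac1{2(2\pi)^3\beta}\int\sum_{0<|\nu|\le s_J}\log\big|1+\lambda\hat W(k)\Pi(k,\nu)\big|\,\di k\;.
\]
Since $\Re\lambda\ge0$, the summand is nonnegative and decreasing in $|\nu|$. By Lemma~\ref{lem:lind} it is at most $C\min\{1,\nu^{-2}\}$. So the limit differs from $\Re\Phi_W(\lambda)$ by at most $C/\beta$. We insert these estimates into \eqref{eq:contour}, enlarge $\eta$, and let $\Omega\to\infty$. As $r^4=|\lambda|^2$, this proves the proposition. \qed

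\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:ring}}\label{sec:sub}

The function
\[
\fs(\lambda):=\cV^{-1}\log|Z(\lambda)|+\Re\Phi_W(\lambda)
\]
is subharmonic in the disc $|\lambda-1|<1$, and upper semicontinuous on its closure. In this disc $|\lambda|^2\le2\Re\lambda$. So Proposition~\ref{prop:Z} implies
\begin{equation}\label{eq:stilde}
\tilde\fs(\lambda):=\fs(\lambda)-2\eta\Re\lambda-C\eps^{12}\le0\;.
\end{equation}

\emph{Lower bound on the energy.} We have $Z(1)\ge e^{-\beta E_W}$. Thus \eqref{eq:stilde} at $\lambda=1$ gives $E_W/L^3\ge\Phi_W(1)-C\eta$.

\smallskip
\emph{Upper bound on the energy.} Let $\lambda_0:=\eps^4$. With the Fermi ball as a trial state we get $\cV^{-1}\log Z(\lambda_0)\ge-\lambda_0I_W-\eps^{12}$ for large $L$. The inequality $\log(1+x)\ge x-x^2/2$ gives $\Phi_W(\lambda_0)\ge\lambda_0I_W-C\lambda_0^2I_W$. Hence $\fs(\lambda_0)\ge-C\eps^{12}$, and
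\begin{equation}\label{eq:small}
\tilde\fs(\lambda_0)\ge-C\eta\lambda_0\;.
\end{equation}
For real $\lambda$, the function $Z$ is non-increasing because $\UUU_W\ge0$, and $\Phi_W'\le I_W$. On the segment $\Sigma:=[1,1+\lambda_0]$ we therefore have
\[
\tilde\fs\le\fs\le\fs(1)+C\eps^8=:-M\;.
\]
We claim that $M\le C\eta\ell$, and we may assume $M>0$. Consider the Green potential
\[
G(\lambda):=\frac1{\lambda_0}\int_0^{\lambda_0}\log\Big|\frac{1-t(\lambda-1)}{\lambda-1-t}\Big|\,\di t\;.
\]
It is continuous on the closed disc, harmonic off $\Sigma$, and zero on the boundary circle. It satisfies $G\le C\ell$ on $\Sigma$ and $G(\lambda_0)\ge c\lambda_0$. The maximum principle on the disc with $\Sigma$ removed gives $\tilde\fs\le-MG/(C\ell)$. Evaluating at $\lambda_0$ and using \eqref{eq:small} proves the claim. Thus
\[
\cV^{-1}\log Z(1)\ge-\Phi_W(1)-C\eta\ell\;.
\]
On the other hand, \eqref{eq:entropy} implies
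\[
Z(1)\le e^{-(\beta-1)E_W}\tr e^{-\HHH_0}\le e^{-(\beta-1)E_W+CL^3}\;.
\]
Since $\beta^{-1}=\eps^{24}$, we conclude that $E_W/L^3\le\Phi_W(1)+C\eta\ell$. \qed

\subsection{Expansion of the Ring Sum}\label{sec:ring}

Let $\hat W(k)=\hbar\kF\hat V(\kF k)$, where $\hat V$ is supported in $|k|\le\kF$. Rescaling $k$ and substituting $\nu=2|k|\mu/\kF$, we find
\begin{align*}
\hbar^2\kF^5\big(\Phi_W(1)-I_W\big)&=\frac{\hbar^2\kF}{8\pi^4}\int|k|\int_0^\infty F\big(Q_k(\mu)\big)\,\di\mu\,\di k\;,\\
Q_k(\mu)&:=\hbar\kF\hat V(k)\,\Pi\big(k/\kF,\,2|k|\mu/\kF\big)\;.
\end{align*}
By Lemma~\ref{lem:lind},
\[
Q_k(\mu)-Q_k^{(0)}(\mu)=-\frac{\hbar\kF\hat V(k)}{48\pi^2(1+\mu^2)^2}\Big(\frac{|k|^2}{\kF^2}+\cO\Big(\frac{|k|^4}{\kF^4}\Big)\Big)\;.
\]
We expand $F$ around $Q_k^{(0)}(\mu)$, using $F'(x)=-x/(1+x)$ and $|F''|\le1$ for $x\ge0$. The terms of order zero and one give \eqref{eq:RPA} and \eqref{eq:curv}, so
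\begin{equation}\label{eq:expand}
\Big|\hbar^2\kF^5\big(\Phi_W(1)-I_W\big)-e_\RPA-e_\curv\Big|\le C\hbar^5\int|k|^5\hat V(k)^2\,\di k\;.
\end{equation}

Now let $\hat V$ be supported in $|k|\le R$. We apply Theorem~\ref{thm:ring} with $\eps=R/\kF$. Its error, multiplied by $\hbar^2\kF^5$, is at most $C\hbar^5|\log\hbar|^{c_0}$. Together with \eqref{eq:scaling} and \eqref{eq:expand}, this proves Theorem~\ref{thm:main}. \qed

\section{Proof of Theorem~\ref{thm:tail}}\label{sec:tail}

Let $\delta:=1/\kF$ and $R:=\hbar^{-4/(a+5)}$. We split $\hat V=\hat V_<+\hat V_>$ with $\hat V_<(k):=\chi(|k|/R)\hat V(k)$, and correspondingly $\hat W=\hat W_<+\hat W_>$. Let $\hat G(k):=\prod_{i=1}^3(1-|k_i|/\delta)_+$. The translates of $\hat G$ by $\delta\ZZZ^3$ form a partition of unity, so
\begin{equation}\label{eq:tent}
\hat W_>(k)\le C\sum_{n\in\ZZZ^3,\ |n|\ge R/2}|n|^{-a}\,\hat G(k-\delta n)\;.
\end{equation}

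\begin{lemma}[Large momentum transfers]\label{lem:tail}
With $t:=CR^{3-a}|\log\delta|$ and for $L$ large,
\[
-t\,(\HHH_0+\delta^4L^3)\le\UUU_{W_>}-I_{W_>}L^3\le t\,(\HHH_0+\UUU_G+\delta^4L^3)\;.
\]
\end{lemma}

\begin{proof}
Fix a normalized state $\psi$, and let $\cX:=\langle\psi,\HHH_0\psi\rangle+\delta^4L^3$. Let $\hat a_p$ be the annihilation operator of $f_p$. Put $c_p:=\hat a_p$ for $|p|>1$, and $c_p:=\hat a_p^*$ for $|p|\le1$. Then $\HHH_0=\sum_p|h_p|c_p^*c_p$. Separating the momenta with $|h_p|\le\delta^2$, we get
\[
\cN:=\sum_p\|c_p\psi\|^2\le C\delta^{-2}\cX\;.
\]
Choose $I$ with $1\le2^I\delta^2<2$. We divide momentum space into the shells
\[
\Sigma_0:=\{|h_p|\le\delta^2\}\;,\qquad\Sigma_i:=\{2^{i-1}\delta^2<|h_p|\le2^i\delta^2\}\quad(1\le i\le I)\;,
\]
and the remainder $\Sigma_{I+1}$, which lies outside the Fermi ball.

For $k\neq0$ we split $\varrho_k=\sum_p\hat a_{p+k}^*\hat a_p=\varrho_k^>+A_k+B_k^*$ as follows. The monomials with both momenta in $\Sigma_{I+1}$ form $\varrho_k^>$. Of the others, $A_k$ collects those that contain an annihilation operator $c_q$ with $q$ in the higher of the two shells (in the common shell, if they coincide). The rest form $B_k^*$. So $A_k$ contains all monomials of type $cc$, and $B_k^*$ contains all monomials of type $c^*c^*$. For $k=0$ we normal order in the $c_p$. This gives $B_0=0$ and $\varrho_0^>+A_0=N-\tr\gamma=o(L^3)$.

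Both $A_k$ and $B_k$ are Fourier coefficients of sums of $\cO(I)$ products of two field operators at the same point. In each product, the right operator annihilates excitations in one shell $\Sigma_i$. The left operator involves only the shells up to $\min\{i,I\}$, so its squared norm is at most $C2^i\delta^2$. With $x_k:=\|A_k\psi\|+\|B_k\psi\|$, Plancherel's theorem gives
\begin{equation}\label{eq:xk}
\frac1{L^3}\sum_kx_k^2\le CI\sum_{i=0}^{I+1}2^i\delta^2\sum_{p\in\Sigma_i}\|c_p\psi\|^2\le C|\log\delta|\,\cX\;.
\end{equation}

Let $M$ and $M'$ be the sums of $\hat a_{p+k}^*\hat a_p$ over two sets $\mathcal S$ and $\mathcal S'$ of momenta $p$. Then
\[
[M^*,M']=\sum_{p\in\mathcal S\cap\mathcal S'}\big(\hat a_p^*\hat a_p-\hat a_{p+k}^*\hat a_{p+k}\big)\;.
\]
With $S_k:=\#\{p\in\Lambda_L:|p|\le1<|p+k|\}$, this yields
\begin{gather*}
\|B_k^*\psi\|^2=\|B_k\psi\|^2+S_k+\cO(\cN)\;,\qquad\|A_k^*\psi\|^2\le\|A_k\psi\|^2+S_k+2\cN\;,\\
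\|(\varrho_k^>)^*\psi\|^2\le\|\varrho_k^>\psi\|^2+2\cN\;.
\end{gather*}
It also yields $\langle M\psi,B_k^*\psi\rangle=\langle B_k\psi,M^*\psi\rangle$ for $M\in\{A_k,\varrho_k^>\}$. Expanding the square, we obtain for $k\ne0$
\begin{equation}\label{eq:square}
\Big|\|\varrho_k\psi\|^2-S_k-\|\varrho_k^>\psi\|^2\Big|\le\tfrac12\|\varrho_k^>\psi\|^2+C\big(x_k^2+\cN+x_kS_k^{\frac12}\big)\;.
\end{equation}
We multiply by $\hat W_>(k)/(2L^3)$ and sum over $k$. The sum of the terms $S_k$ is $I_{W_>}L^3+o(L^3)$. For the last bracket, we use \eqref{eq:xk}, the Cauchy--Schwarz inequality, and
\[
\hat W_>\le CR^{-a}\;,\qquad\frac1{L^3}\sum_k\hat W_>(k)\le CR^{3-a}\delta^3\;,\qquad\frac1{L^3}\sum_k\hat W_>(k)^2S_k\le CR^{4-2a}\delta^4L^3\;.
\]
Its contribution is at most $CR^{3-a}|\log\delta|\,\cX$. This proves the lower bound.

For the upper bound we must also estimate $\|\varrho_k^>\psi\|^2$, which we do by Wiener's positivity argument. Normal ordering shows that
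\[
\|\varrho_k^>\psi\|^2=\int e^{ik\cdot(x-y)}\rho_2^>(x,y)\,\di x\,\di y+\cO(\cN)\;,
\]
where $\rho_2^>\ge0$ is the two-particle density of the particles with momenta in $\Sigma_{I+1}$. The inverse Fourier transform of $\hat G$ is nonnegative. By Poisson summation, the Fourier series with coefficients $\hat G(k-\delta n)$ is therefore bounded in modulus by the one with coefficients $\hat G(k)$. Hence
\begin{align*}
\frac1{L^3}\sum_k\hat G(k-\delta n)\|\varrho_k^>\psi\|^2&\le\frac1{L^3}\sum_k\hat G(k)\|\varrho_k^>\psi\|^2+C\delta^3\cN\\
&\le C\big(\langle\psi,\UUU_G\psi\rangle+|\log\delta|\,\cX\big)\;.
\end{align*}
In the last step we used \eqref{eq:xk}, the bound \eqref{eq:square} for $k\ne0$, and $\|\varrho_0^>\psi\|\le x_0+o(L^3)$. Summing over $n$ with \eqref{eq:tent} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
For large $\rho$ we have $t\le\frac12$. Let $W_-:=W_</(1-t)$ and $W_+:=(W_<+tG)/(1+t)$. Lemma~\ref{lem:tail} gives
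\[
(1-t)\,\mathsf e^-_{W_-}-t\delta^4\le\mathsf e_W^\pm-I_{W_>}\le(1+t)\,\mathsf e^+_{W_+}+t\delta^4\;.
\]
Theorem~\ref{thm:ring} applies to $W_\pm$ with $\eps=2R\delta$. The quantity $I_W$ is linear in $W$, and $I_G\le C\delta^4$. From $|F(x)-F(y)|\le\frac12|x^2-y^2|$ and Lemma~\ref{lem:lind}, any two interactions supported in $|k|\le1$ satisfy
\[
\big|(\Phi_{W_1}(1)-I_{W_1})-(\Phi_{W_2}(1)-I_{W_2})\big|\le C\int|k|\,\big|\hat W_1(k)^2-\hat W_2(k)^2\big|\,\di k\;.
\]
Since $\int|k|\hat W^2\le C\delta^4$, we conclude that
\[
\big|(\mathsf e_W^\pm-I_W)-(\Phi_{W_<}(1)-I_{W_<})\big|\le C\big(R^{3-a}\delta^4+R^8\delta^8\big)|\log\delta|^{c_0}\;.
\]
We multiply by $\hbar^2\kF^5$. By the choice of $R$, the right-hand side becomes $C\hbar^{5-\frac{32}{a+5}}|\log\hbar|^{c_0}$. Finally we apply \eqref{eq:expand} to $V_<$, with an error of at most $C\hbar^5R^2$. Replacing $V_<$ by $V$ changes $e_\RPA$ by at most $C\hbar R^{4-2a}$, and $e_\curv$ by at most $C\hbar^3R^{6-2a}$. These three errors are smaller than the previous one, so \eqref{eq:scaling} gives the theorem.
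\end{proof}

\appendix

\section{Probability of Regular Fields}\label{app}

We use three known results.

\smallskip
\noindent(i) \emph{Noncommutative Khintchine inequality} \cite{LP86,Buc01}. Let $Y=\sum_i\xi_iY_i$ be a finite sum, with independent standard Gaussians $\xi_i$ and Hilbert--Schmidt operators $Y_i$. For every integer $m\ge1$,
\[
\EEE\big[\tr(Y^*Y)^m\big]\le(2m)^m\max\big\{\tr(\EEE Y^*Y)^m,\ \tr(\EEE YY^*)^m\big\}\;.
\]
Suppose that $\|\EEE Y^*Y\|\le\varsigma^2$, $\|\EEE YY^*\|\le\varsigma^2$ and $\EEE\|Y\|_\HS^2\le\eps^{-C}\varsigma^2$. Then the choice $m=\lceil\ell\rceil$ gives $\EEE\|Y\|\le C\ell^{1/2}\varsigma$.

\smallskip
\noindent(ii) \emph{Gaussian tails and chaining} \cite[Ch.~3 and~11]{LT91}. A centered Gaussian vector $Y$ in a Banach space satisfies $\PPP(\|Y\|>x\,\EEE\|Y\|)\le2e^{-cx^2}$. Let $Y(t)$ be a continuous centered Gaussian process with values in a Banach space, indexed by a convex subset of $\RRR^4$ of diameter at most $\eps^{-C}$. If
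\[
\EEE\|Y(t)\|\le\varsigma\;,\qquad\EEE\|Y(t)-Y(t')\|\le\eps^{-C}\varsigma\,|t-t'|^{\frac12}\;,
\]
then the tail bound and Dudley's chaining argument give $\EEE\sup_t\|Y(t)\|\le C\ell^{1/2}\varsigma$.

\smallskip
\noindent(iii) \emph{Gaussian correlation inequality} \cite{Roy14}. For a centered Gaussian measure on $\RRR^n$ and finitely many closed symmetric convex sets $\cK_i$, one has $\PPP(\bigcap_i\cK_i)\ge\prod_i\PPP(\cK_i)$.

\begin{proof}[Proof of Lemma~\ref{lem:prob}]
By homogeneity we may take $r=1$. Let $\zeta=4\sM\xi$. The coefficients $\hat v_\zeta(k,\nu)$ are orthogonal in $L^2(\PPP)$, have second moments at most $C/\cV$, and vanish for $|k|>\eps$. We will impose local conditions that together imply regularity, and combine them by (iii).

\smallskip
\emph{Variance of a factor.} Translations do not affect \eqref{eq:R2}, so we take $y=0$. Fix $j$, $n$, $\alpha$ and the type of the factor $F$. There are at most $\eps^{-C}$ such choices. Let $0\le\vartheta_n\le1$ be a cutoff in momentum space that is smooth on the scale $\eps$, equals $1$ on $A_n$, and is supported in $A_{n-1}\cup A_n\cup A_{n+1}$. It suffices to bound
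\[
Y(\tau,q):=F\,\vartheta_n(-i\nabla)\;.
\]
For all $p\in\RRR^3$ and $s>0$,
\begin{equation}\label{eq:vol}
\Big|\big\{k:|k|\le\eps,\ \big|2k\cdot p\pm|k|^2\big|\le2s\big\}\Big|\le\frac{C\eps^2s}{|p|+\eps}\;.
\end{equation}
Indeed, for $|p|\ge2\eps$ the derivative of $2k\cdot p\pm|k|^2$ in the direction of $p$ is at least $|p|$. For $|p|\le2\eps$, the set lies in a region where $|k\pm p|^2$ ranges over an interval of length $4s$ inside $[0,9\eps^2]$. Such a region has volume at most $C\eps s$.

The operators $\EEE Y^*Y$ and $\EEE YY^*$ are diagonal in momentum space. There are at most $\beta s_j$ frequencies with $0<|\nu|\le s_j$. By \eqref{eq:symbol} and \eqref{eq:vol}, both operators therefore have norm at most
\begin{equation}\label{eq:var}
\frac C\cV\cdot\beta s_j\cdot s_j^{-2}\cdot\frac{L^3\eps^2s_j}{(n+1)\eps}=C\fa_n^2\;.
\end{equation}

\emph{Localization.} The function $p\mapsto m(k,\nu,p+q)\vartheta_n(p)$ is smooth and supported in $|p|\le3\beta$. Its derivatives of order at most $20$ are bounded by $\eps^{-C}$. Integration by parts and Poisson summation show that the integral kernel of $Y$ satisfies
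\begin{equation}\label{eq:kernel}
\big(\EEE|Y(x,x')|^2\big)^{\frac12}\le\eps^{-C}\big(1+\dist(x,x')\big)^{-10}\;,
\end{equation}
with the distance taken on the torus. The same holds for the first derivatives of the kernel in $\tau$ and $q$.

Partition $\TTT_L$ into equal cubes of side between $\ell_*$ and $2\ell_*$, where $\ell_*:=\eps^{-C_1}$. For two cubes $\Delta,\Delta'$, let $Y_{\Delta\Delta'}:=1_\Delta Y1_{\Delta'}$ and $d:=\dist(\Delta,\Delta')/\ell_*$. If $d=0$, then (i), \eqref{eq:var} and \eqref{eq:kernel} give $\EEE\|Y_{\Delta\Delta'}\|\le C\ell^{1/2}\fa_n$. Otherwise $d\ge1$, and \eqref{eq:kernel} gives
\[
\EEE\|Y_{\Delta\Delta'}\|_\HS\le\eps^{-C}(2\ell_*)^3(d\ell_*)^{-10}\le\fa_nd^{-10}\;,
\]
provided that $C_1$ is large. Here we used $\fa_n\ge c\eps^{13}$. The derivative version of \eqref{eq:kernel} supplies the increment bound in (ii). So in all cases
\[
\EEE\sup_{\tau,q}\|Y_{\Delta\Delta'}\|\le C\ell\,\fa_n(1+d)^{-10}\;.
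\]
For every pair of cubes we impose the condition
\begin{equation}\label{eq:local}
\sup_{\tau,q}\|Y_{\Delta\Delta'}\|\le c\,\ell^2\fa_n(1+d)^{-4}\;.
\end{equation}
By the Schur test, these conditions imply \eqref{eq:R2} if $c$ is small. By (ii), condition \eqref{eq:local} fails with probability at most $2\exp(-c\ell^2(1+d)^{12})$. For fixed $\Delta$, the sum of these probabilities over $\Delta'$ and over the $\eps^{-C}$ choices made above is at most $\frac14$.

\smallskip
\emph{The scalar fields.} At each point, $v^0$, $\vmid$ and $\nabla b$ have second moments at most $C\eps^3\beta^{-1}$, $C\eps^3\beta^3$ and $C\eps^5\beta^{-3}$, respectively. They satisfy the increment bound of (ii) in the variables $(\tau,x)$, uniformly in $\Omega$. For $\nabla b$ this follows from
\[
\beta^{-1}\sum_{\nu\ne0}\min\{\nu^{-2},|\tau-\tau'|^2\}\le C|\tau-\tau'|\;.
\]
The thresholds in \eqref{eq:R1} exceed these standard deviations by a factor of at least $c\eps^{-3/2}$. So by (ii), the probability that \eqref{eq:R1} fails somewhere in $[0,\beta]\times\Delta$ is at most $\frac14$.

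\smallskip
Each local condition defines a closed symmetric convex subset of $\cE$. Their failure probabilities $p_i$ satisfy $p_i\le\frac12$ and $\sum_ip_i\le L^3$. By (iii), all conditions hold simultaneously with probability at least $\prod_i(1-p_i)\ge e^{-2L^3}$.
\end{proof}

\end{document}
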